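\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}\newcommand{\A}{\mathbb A}\newcommand{\cO}{\mathcal O}
\newcommand{\GL}{{\rm GL}}\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\diag}{diag}\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\disc}{disc}

\begin{document}

\title{On Dedekind's conjecture and the exterior square $L$-function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that $\zeta_K(s)/\zeta(s)$ is entire for every number field $K$. We first prove that Artin representations induced from characters of totally real fields are automorphic, and then pass to all fields by Poisson summation. We also deduce consequences for exterior square and adjoint $L$-functions.
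\end{abstract}

\maketitle

\section{Introduction}

Let $\pi$ be a cuspidal automorphic representation of $\GL_n$ over $\Q$. In \cite{KR12}, Kewat and Raghunathan compared three constructions of $L(s,\pi,\wedge^2)$: by Galois parameters, by the integrals of Jacquet and Shalika, and by the Langlands--Shahidi method. The comparison has been carried further in \cite{Jo20,Rag26,JY26}. It shows that the Galois $L$-function has only the poles it ought to have.

One expects more. A pole at $s=1$ should come from a trivial summand in the exterior square of the parameter, so $L(s,\pi,\wedge^2)/\zeta(s)$ should then be entire. For monomial parameters this leads to Dedekind's conjecture, which is the main result of this paper.

\begin{theorem}\label{main}
For every number field $K$, the function $\zeta_K(s)/\zeta(s)$ is entire.
\end{theorem}

This is due to Aramata and Brauer when $K$ is normal, and to Uchida and van der Waall \cite{Uch75,vdW75} when its normal closure is solvable. Calegari \cite{Cal13} treated certain quintic fields. Following \cite{JZ87}, Yang \cite{Yan20} showed that the conjecture follows from the holomorphy of adjoint $L$-functions. The very recent preprint \cite{Pre26} announces Artin's holomorphy conjecture, which would contain Theorem \ref{main}, together with the extended Riemann hypothesis. We have not verified that work and make no use of it. We obtain Theorem \ref{main} from the next two theorems, the first of which asserts automorphy and not only holomorphy.

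\begin{theorem}\label{aut}
Let $\chi$ be a character of finite order of the Galois group of a totally real field $K$. Then $\Ind_K^\Q\chi$ agrees at almost all primes with an isobaric sum of unitary cuspidal representations.
\end{theorem}

\begin{theorem}\label{removal}
Let $s_0$ be non-real, with $0<\re s_0<1$. If $\zeta_K$ vanishes to order at least $m$ at $s_0$ for all totally real $K$ of degree $n$, then it does so for all $K$ of degree $n$.
\end{theorem}

We deduce the strong Artin conjecture for representations with totally real splitting field, and hence the automorphy of their exterior squares (Corollary \ref{artin}). We also obtain divisibility by $\zeta(s)$ for exterior squares of monomial representations, and for many Rankin--Selberg $L$-functions (Corollaries \ref{ext} and \ref{adj}). We have not been able to prove that the exterior square of a general $\pi$ is automorphic.

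Theorem \ref{aut} rests on two inputs. The first is non-solvable base change for conjugate self-dual cohomological representations. As in the work of Khare--Wintenberger and Dieulefait \cite{KW09,Die15}, we use chains of congruences, with auxiliary ramification to keep the residual images large. The chains exist because a Hecke algebra has connected spectrum, an idea that goes back to Mazur \cite{Maz77}. The second input is a converse theorem which, unlike those of \cite{CPS94}, needs only these representations as twists. Its test functions are modelled on the vectors of Howe and Rodier and on those of \cite{NV21}. Theorem \ref{removal} comes from a Lie algebra form of the Jacquet--Zagier formula.

Section \ref{pre} fixes notation. Sections \ref{irm} and \ref{cong} collect what we need about integral representations and congruences. The two inputs are proved in Sections \ref{bc} and \ref{conv}. After a local lemma in Section \ref{orb}, we prove the three theorems in Section \ref{proof}, and give the applications in Section \ref{appl}.

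\section{Notation and Preliminaries}\label{pre}

Let $E$ be an imaginary quadratic field of discriminant $-D$ in which $2$ splits. We write $\cO$ for its integers, $\A_E$ for its ad\`eles, $E_p=E\otimes\Q_p$ and $\cO_p=\cO\otimes\Z_p$. Put $\psi(z)=\psi_\Q((z-\bar z)/\sqrt{-D})$, where $\psi_\Q$ is the standard character. Then $\psi$ is trivial on $E$ and on $\A_\Q$, and has conductor $\cO_p$ at every $p$.

Let $U_n\subset\GL_n$ be the upper unipotent group, on which $\psi$ defines the usual character. Let $P_n$ be the stabiliser of the column vector $e_1$. We write $R$ for right translation, $\|g\|$ for the ad\`elic height, $W_\varphi$ for the Whittaker coefficient of an automorphic function $\varphi$, and $\langle\ ,\ \rangle$ for the inner product on $U_n\backslash P_n$. An $L$-function is \emph{nice} if it and its dual are entire, are bounded in vertical strips, and satisfy the standard functional equation.

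A representation $\pi$ of $\GL_N$ over a CM field $F$ is \emph{polarized} if it is cuspidal, regular algebraic and conjugate self-dual. It then has $\ell$-adic Galois representations $r(\pi)$, compatible with $\pi$ at all places (see \cite{BLGGT14,Car14}). \emph{Weight zero} means that the Hodge--Tate weights are $0,\dots,N-1$. We call a supercuspidal representation \emph{of unramified type} if its parameter is induced from a character of the unramified extension of degree $N$.

\section{The Rankin--Selberg integral representation}\label{irm}

Let $N=2d+1$, and identify $h\in\GL_d$ with $\diag(h,1_{d+1})$. Let $Q$ be the stabiliser of $e=e_{d+1}$, and put
\[
\alpha=\begin{pmatrix}0&1_{d+1}\\1_d&0\end{pmatrix},\qquad
u(z)=\begin{pmatrix}1_d&0&z\\&1&0\\&&1_d\end{pmatrix}.
\]
Then $hu(z)\in Q$ and $\alpha Q\alpha^{-1}=P_N$.

\subsection{The Local Theory}

\begin{lemma}\label{kernel}
Let $S$ be a finite set of places. Let $\kappa,\kappa'$ be smooth Whittaker functions on $P_n(E_S)$, supported near $1$ modulo $U_n$. There is a Schwartz function $\lambda$ on $P_n(E_S)$ with $R(\lambda)W=\langle W,\kappa'\rangle\kappa$ for all Whittaker functions $W$ of moderate growth on $P_n(E_S)$. Its seminorms of order $j$ are bounded by the derivatives of $\kappa'$ of order $O(j+1)$. For a smooth automorphic function $\varphi$ of uniform moderate growth and $g\in\GL_n(\A_E^S)$,
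\begin{equation}\label{fourier}
R(\lambda)\varphi(g)=\sum_{\gamma\in U_n(E)\backslash P_n(E)}\kappa(\gamma_S)\,\langle W_\varphi(\,\cdot\,\gamma^Sg),\kappa'\rangle .
\end{equation}
\end{lemma}

\begin{proof}
We use induction on $n$. Let $\hat\lambda(g,\eta)$, for $g\in\GL_{n-1}$, be the Fourier transform of $\lambda$ along the first row. Then
\[
R(\lambda)W(g_1)=\int\hat\lambda(g,g_1^{-1}e_1)W(g_1g)\,dg .
\]
Choose a smooth section $s$ of $g\mapsto g^{-1}e_1$ near $e_1$. Define $p\mapsto\hat\lambda(s(\eta)^{-1}ps(\eta'),\eta)$ to be the kernel on $P_{n-1}$ attached to $\kappa(\cdot\,s(\eta))$ and $\kappa'(\cdot\,s(\eta'))$, times the appropriate Jacobian. This gives the formula and the bounds. At each stage $\hat\lambda$ vanishes at $\eta=0$. So the degenerate terms in the row-by-row Fourier expansion of $\varphi$ are killed, which gives \eqref{fourier}.
\end{proof}

\begin{lemma}\label{support}
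Let $W$ be a Whittaker function on $\GL_N(E_p)$, fixed by the subgroup of $Q(\cO_p)$ of level $p^a$, $a\ge0$. If $W(\alpha hu(z))\ne0$, then $z$ and $h^{-1}e_1$ have entries in $p^{-Ca}\cO_p$, with $C=C(d)$. At the infinite place, $W(\alpha hu(z))$ decays rapidly in $z$ and $h^{-1}e_1$ if the derivatives of $W$ are bounded.
\end{lemma}

\begin{proof}
Translate on the right by the elementary matrix with a row vector $y$ in row $d+j$ and the first $d$ columns. If $j\le d$ and the columns $z_1,\dots,z_{j-1}$ vanish, this multiplies $W(\alpha hu(z))$ by $\psi(-yz_j)$. So $z_j$ is bounded, and we absorb it into $W$ and continue. When $z=0$ and $j=d+1$, the factor is $\psi(yh^{-1}e_1)$.
\end{proof}

\subsection{The Global Theory}

Let $\Pi=\otimes'\Pi_v$ be the admissible representation of $\GL_d(\A_E)$ attached to an Artin representation. Fix a factorisable $W\in\mathcal W(\Pi,\bar\psi)$. Let $V$ be a finite sum of functions $\chi(t)V_\chi(|t|)$ on the id\`ele class group, with $\chi$ of finite order and $V_\chi\in C_c^\infty(\R_{>0})$. For a cusp form $\varphi$ on $\GL_N$, put
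\begin{align*}
A(\varphi,V)&=\int_{U_d\backslash\GL_d}W_\varphi(h)W(h)V(\det h)|\det h|^{-d-1}dh,\\
B(\varphi,V)&=\int_{U_d\backslash\GL_d}\int_{M_d}W_\varphi(\alpha hu(z))W(h)V(\det h)|\det h|^{-1}dz\,dh,
\end{align*}
the integrals being over $\A_E$-points. Suppose $V$ is supported in $Z^{-1}\le|t|\le Z$. Lemma \ref{support} and the usual gauge estimates show that
\begin{equation}\label{apriori}
|A(\varphi,V)|+|B(\varphi,V)|\ll (Z\cdot{\rm level}(\varphi))^C\,\sup|V|\cdot\|\varphi\|_C,
\end{equation}
where $\|\cdot\|_C$ is a Sobolev norm of fixed order. The local functional equations \cite{JPSS83,Jac09} and Mellin inversion give the following.

\begin{proposition}\label{fe}
If $\varphi$ lies in a cuspidal representation $\tau$, and $L(s,\tau\times\Pi\otimes\chi)$ is nice for all $\chi$ of finite order, then $A(\varphi,V)=B(\varphi,V)$.
\end{proposition}

\section{The method of congruences}\label{cong}

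\subsection{The Local Theory}

Two local $\ell$-adic representations \emph{connect} if they lie on a common geometric component of a lifting ring, taken potentially crystalline when $v\mid\ell$ \cite[\S\S1.3--1.4]{BLGGT14}. They \emph{potentially connect} if this holds over a finite extension. It is standard that this happens in each of the following cases.
\begin{enumerate}
\item[(a)] $v\nmid\ell$, and both are potentially unramified or both are twists of Steinberg.
\item[(b)] $v\mid\ell$, and both are crystalline and ordinary of the same weights.
\item[(c)] $v\mid\ell$ is unramified, $\ell>N^2$, and both are crystalline of weight zero with the same reduction.
\end{enumerate}

A tame inertial type over $\Q_\ell$ is given by a permutation and by base $\ell$ digits $\nu=(\nu_1,\dots,\nu_N)$. By \cite[Theorem 7.3.2]{LLHLM23} there is a non-zero polynomial $P$ over $\Z$, independent of $\ell$, with the following property. If $P(\nu)\not\equiv0\bmod\ell$, then the weight zero potentially crystalline lifting ring of this type of any semisimple representation is a domain or zero.

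The polynomial depends on the ramification index of the coefficients. However, these rings are versal to local models cut out by equations of bounded degree. So their geometric components are bounded in number, and are defined over extensions of bounded degree. We may therefore choose $P$ so that the rings are geometrically irreducible. We call a type \emph{generic} if $P(\nu+(a,\dots,a))\not\equiv0$ for some $a$; this shift is only a twist. We then have a fourth case.
\begin{enumerate}
\item[(d)] The field is $\Q_\ell$, and both are potentially crystalline of weight zero, with the same generic type and the same semisimplified reduction.
\end{enumerate}
Indeed, we may choose lattices with semisimple reduction, and these connect. Any two lattices in one representation potentially connect, by the proof of \cite[Lemma 1.4.1]{BLGGT14}.

\subsection{The Global Theory}

Let $N$ be odd, and let $F$ be a CM field whose only roots of unity are $\pm1$. Let $r$ be an $N$-dimensional $\ell$-adic representation of $G_F$, unramified almost everywhere, with $r^c\simeq r^\vee\epsilon^{1-N}$. Suppose that $\bar r\simeq\bar r(\pi)$ with $\pi$ polarized.

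\begin{theorem}[{\cite[Theorems 4.2.1 and 4.4.1]{BLGGT14}}]\label{blggt}
Suppose that $\ell>2N+2$, that $\bar r$ is irreducible on $G_{F(\zeta_\ell)}$, and that $r(\pi)$ is potentially diagonalizable above $\ell$.
\begin{enumerate}
\item If $r$ is regular and potentially diagonalizable above $\ell$, it is automorphic.
\item Prescribe local lifts of $\bar r$ at a finite set of places split over $F^+$, including the ramified places and those above $\ell$, where the lifts are regular and potentially diagonalizable. Then $\bar r$ has a polarized automorphic lift which connects to them and is unramified elsewhere.
\end{enumerate}
\end{theorem}

Fontaine--Laffaille representations and sums of crystalline characters are potentially diagonalizable.

\begin{theorem}[{\cite[Theorem 5.1]{Tho17}}]\label{thorne}
Let $\ell$ be any prime. If $\bar r(G_{F(\zeta_\ell)})$ is adequate, and $r$ and $r(\pi)$ potentially connect at all finite places, then $r$ is automorphic.
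\end{theorem}

We may say ``potentially'' here because, for representations which remain irreducible, automorphy is unaffected by solvable CM base change \cite[Lemma 2.2.2]{BLGGT14}. An irreducible group $H\subset\GL_N(k)$ is \emph{adequate} if $H^1(H,k)=H^1(H,M_N(k)/k)=0$ and its semisimple elements span $M_N(k)$. This is automatic if $\ell\ge2N+3$; see \cite[Theorem 1.1]{GHT17}.

\section{Base change to totally real fields}\label{bc}

\begin{theorem}\label{basechange}
Let $N\ge5$ be prime. Let $K$ be totally real with normal closure $\tilde K$, and suppose that the only roots of unity in $\tilde KE$ are $\pm1$. Let $p_0$ split completely in $\tilde KE$. Let $\tau$ be a polarized representation of $\GL_N(\A_E)$ which is supercuspidal of unramified type above $p_0$. Then $\tau$ has a cuspidal base change to $KE$, compatible at all places.
\end{theorem}

\begin{proof}
We work over CM fields $F=F^+E$ obtained from $E$ by solvable extensions. We choose them linearly disjoint from the fields cut out by the residual representations in use, and so that $KF$ has no new roots of unity. We also arrange that $F^+\ne\Q$, that $F/F^+$ is unramified at all finite places, and that the places in Theorem \ref{blggt}(2) split over $F^+$.

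Call a polarized $\pi$ over $F$ \emph{good} if $r(\pi)|_{G_{KF}}$ is automorphic. This does not depend on $\ell$, and we must show that $\tau$ is good. Let $\tau_0$ satisfy the same hypotheses as $\tau$ and be induced from a character of a cyclic CM extension of degree $N$ in which $p_0$ is inert. It is good by cyclic automorphic induction \cite{AC89}. We will join $\tau$ to $\tau_0$ by congruences. Steps 1 to 3 are applied to both at once, and preserve goodness by Theorem \ref{blggt}(1) over $KF$.

We will use the following remark. Suppose that $\bar r$ is irreducible on $G_{KF}$, and that $r$ is crystalline at an unramified place above $\ell$, with weights in an interval of length $h<(\ell-1)/N$. Then
\begin{equation}\label{irred}
\bar r\text{ is irreducible on }G_{KF(\zeta_\ell)}.
\end{equation}
Otherwise $\bar r\simeq\bar r\otimes\bar\epsilon^{(\ell-1)/N}$, since $N$ is prime. This is impossible, because the digits of its tame inertial characters lie in that interval.

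\smallskip
\emph{Step 1: supercuspidal types.} By Zsigmondy's theorem there are arbitrarily large primes $t$, and integers $k$ prime to $N$, such that $\zeta=p_0^k$ has order $N$ modulo $t$. In the residual representations modulo $t$, the element ${\rm Frob}_{p_0}^k$ has eigenvalues $c,c\zeta,\dots,c\zeta^{N-1}$ for some $c$. Choose a large prime $p_1\equiv\zeta\bmod t$, split completely in $\tilde KF$, with the same Frobenius class. At a place above $p_1$, these representations lift to representations induced from a tame character of the unramified extension of degree $N$. We may take this character to be any one of order $t$ on inertia.

This type can be taken generic. Modulo $p_1$, its digits are the numbers $-\{b\zeta^i/t\}$, where $b$ is at our disposal. As $t\to\infty$ these points become dense in $\{\sum x_i=0\}\subset(\R/\Z)^N$, because a non-zero cyclotomic integer has only finitely many prime factors. So we can choose $b$ for which the corresponding polynomial in the shift $a$ is not zero, and then take $p_1$ large.

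Theorem \ref{blggt}(2) adds this type at one conjugate pair of places above $p_1$. We repeat the construction with different primes $t$ and $p_2$, keeping $p_0$ split. From now on $p_1$ and $p_2$ split completely in all extensions. A representation with these two types is irreducible on $G_{KF}$ modulo every prime.

\smallskip
\emph{Step 2: weight zero.} Take another large prime $t$. Enlarge $F$ so that $\bar\epsilon$ and the residual representations modulo $t$ are trivial above $t$, and at all ramified places not above $p_1p_2$. Theorem \ref{blggt}(2) gives congruent representations of weight zero, ramified only at the two types.

\smallskip
\emph{Step 3: Steinberg places and reflections.} Let $M_0$ consist of the primes up to $N^2$ and those ramified in $\tilde KF$. Take a large prime $t$. Let $L/\Q$ be a Galois extension containing $F(\zeta_t)$ and splitting both residual representations modulo $t$.

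There are a prime $q_1$, split completely in $L$, and a real subfield of $\Q(\zeta_{q_1})$ in which $p_1,p_2$ split completely and the primes of $M_0$ have local degrees divisible by $2[L:\Q]$. This follows from Chebotarev's theorem, since the Galois group of the $m$-th roots of these primes over $L(\zeta_{2m})$ has index bounded independently of $m$. Replace $F$ by its compositum with this field.

Fix a place $w$ of $F$, split over $F^+$ and prime to everything chosen so far. Only finitely many algebraic numbers of degree at most $N$ over $F$ have all absolute values $1$ and denominator dividing $w\bar w$. Let $q_2$ be a new prime which splits completely in the field they generate over $LF$. Put $M=M_0\cup\{q_1,q_2\}$. At the places $v$ above $M$, the residual representations are trivial and $\mathrm Nv\equiv1\bmod t$, so Steinberg lifts exist.

Only finitely many extensions $F'/F$ of degree $N$ are unramified outside $M\cup\{p_1,p_2\}$. Choose a non-empty finite set $\mathcal R$ of places of degree one, above distinct large primes $\equiv1\bmod t^2$, so that in each $F'$ some $v\in\mathcal R$ does not split completely. We may assume that the residual Frobenius elements at $\mathcal R$ are semisimple. At $v\in\mathcal R$ take a lift of generic type $\bigoplus\theta^{a_i}$. Here $\theta$ has order $t^2$, the $a_i$ are distinct, and only $a_1$ is prime to $t$.

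Let $\mathcal B$ be the set of polarized representations over $F$ of weight zero which are unramified twists of Steinberg above $M$, have the chosen types, and are unramified elsewhere. By Theorem \ref{blggt}, both $\tau$ and $\tau_0$ are joined to members of $\mathcal B$.

\smallskip
\emph{Step 4: congruences within $\mathcal B$ preserve goodness.} Let $\pi,\pi'\in\mathcal B$ be congruent modulo a prime above $\ell$, with $\pi$ good. If $\ell\notin M$, they are crystalline at some place above $\ell$. So \eqref{irred} gives adequacy, and Theorem \ref{thorne} applies by (a), (c) and (d).

Let $\ell\in M$. We claim that $H=\bar r(G_F)$ is primitive. If not, it permutes $N$ lines, and the stabiliser of one of them defines one of the fields $F'$. At each $v\in\mathcal R$ these lines are the eigenlines of inertia. Hence $v$ splits completely in $F'$, which is a contradiction.

Now $H$ contains a pseudo-reflection of order $t$. By Wagner's classification of such primitive groups \cite{Wag78}, it has a normal subgroup $H_0={\rm SL}_N(\ell^a)$ or ${\rm SU}_N(\ell^a)$ with $\ell^a\ge t-1$. The index is prime to $\ell$. As $t$ is large, $H_0\subset\bar r(G_{KF(\zeta_\ell)})$, and this gives adequacy for $\ell\ge2N+3$. For the finitely many smaller $\ell$, the field of definition is large. Then $H^1(H_0,k)=H^2(H_0,k)=0$, the natural module has no self-extensions by generic cohomology \cite{CPSK77,Avr81}, and the conjugates of the diagonal torus span $M_N(k)$. So the image is adequate in all cases.

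Being Steinberg of weight zero, $\pi'$ and the base change of $\pi$ are ordinary at $\ell$. They lie in Hida families over $F$ and $KF$ respectively (\cite{Ger19}; see \cite{BCGP25} for $\ell=2$). Approach them by points $\pi'_j$ and $\Pi_j$ having the same strictly dominant parallel weights, tending $\ell$-adically to zero. These points are crystalline. By (a), (b) and Theorem \ref{thorne}, each $r(\pi'_j)|_{G_{KF}}$ is automorphic. It is ordinary, of a fixed tame level. So the limit $r(\pi')|_{G_{KF}}$ is a weight zero point of the ordinary Hecke algebra over $KF$. It is classical by the control theorem, and $\pi'$ is good.

\smallskip
\emph{Step 5: connectedness.} Let $G$ be the definite unitary group of a division algebra of degree $N$ over $F$, ramified exactly at the Steinberg and supercuspidal places. On $G$ all our types are characters, of unit groups of division algebras or of Iwahori subgroups. By base change and descent \cite{HL04}, \cite[\S3.3]{CHT08}, $\mathcal B$ is the set of Hecke eigensystems in a space of functions on $G(F^+)\backslash G(\A_f)$ transforming by a character of a compact open subgroup $U$. Put $Y=G(F^+)\backslash G(\A_f)/U$.

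An element of $G(F^+)$ which fixes a point, or identifies two of its $T_w$-neighbours, has a characteristic polynomial which splits at $q_2$. It is therefore central, and so equals $\pm1$. Thus our space has an orthonormal basis indexed by $Y$, and the entry of $T_w$ at any pair of neighbours is a root of unity.

Let $\varepsilon$ be the projection onto the good eigensystems. By Step 4 it is integral at every prime, so its entries are algebraic integers. Every Galois conjugate of $\varepsilon$ lies in an algebra of commuting normal operators, and so is an orthogonal projection. Hence the diagonal entries have all their conjugates in $[0,1]$. They are therefore $0$ or $1$, and $\varepsilon$ is multiplication by the characteristic function of a non-empty set $Y_0\subset Y$.

Since $\varepsilon$ commutes with $T_w$ and its adjoint, strong approximation shows that $Y_0$ is a union of fibres of the determinant. If $Y_0\ne Y$, the twists of a good eigenform by characters of the determinant are linearly dependent. Its Galois representation then has a non-trivial self-twist, so it is induced. This contradicts the primitivity proved in Step 4. Hence $\varepsilon=1$, and $\tau$ is good.
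\end{proof}

\section{A converse theorem}\label{conv}

\begin{theorem}\label{converse}
Let $\Pi$ be attached to a $d$-dimensional Artin representation of $G_E$, unramified outside a non-empty finite set $S$ of split primes. Suppose that $L(s,\tau\times\Pi\otimes\chi)$ is nice for all $\chi$ of finite order and all polarized $\tau$ on $\GL_{2d+1}$ which are supercuspidal of unramified type above $S$. Then $\Pi$ agrees outside $S$ with an isobaric sum of unitary cuspidal representations.
\end{theorem}

We apply Proposition \ref{fe} to Poincar\'e series. For these, $B$ reduces to a single term, while $A$ is a Whittaker coefficient of an automorphic function on $\GL_d$. Below, a subscript or superscript $S$ refers to $S\cup\{\infty\}$.

\subsection{The Poincar\'e series}

Let $X=\{x\in{\rm Res}_{E/\Q}\GL_N:x\bar x=1\}$, with the action $x\cdot g=g^{-1}x\bar g$. For a Schwartz function $f$ on $X(\A_\Q)$ put
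\[
\varphi_f(g)=\sum_{x\in X(\Q)}f(x\cdot g).
\]
The contribution of the orbit of $1$ to $W_{\varphi_f}$ is the product of the local functions
\[
W^0_{f_v}(g)=\int_{U_N(\Q_v)\backslash U_N(E_v)}f_v(1\cdot ug)\bar\psi(u)\,du .
\]

Let $\Delta_i$ be the lower left $i\times i$ minor. Every $U_N$-orbit contains a monomial matrix. It contributes only if $\psi$ is trivial on its stabiliser, and then its permutation sends each simple root to a simple or a negative root. It follows that
\begin{equation}\label{relevant}
\text{a contributing orbit with }\Delta_1=\dots=\Delta_{N-1}=0\text{ contains a scalar.}
\end{equation}

Let $\Omega=\{\Delta_d\ne0\}$, and let $U$ be the unipotent radical of type $(d,1,d)$. By Gaussian elimination, each point of $\Omega$ is uniquely $x(\gamma,\zeta)\cdot u$, with $u\in U$, $\zeta\bar\zeta=1$ and
\[
x(\gamma,\zeta)=\begin{pmatrix}&&\gamma^{-1}\\&\zeta&\\\bar\gamma&&\end{pmatrix}.
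\]
Write $ue=e+y$. Then $xe$ is a multiple of $e$ exactly when $y=0$. For a row vector $\xi$ put
\[
F_v(\gamma,\xi)=\int_{U(E_v)}f_v(x(\gamma,1)\cdot u)\,\bar\psi(\xi y+u_{d+1,d+2})\,du .
\]
Suppose that some $f_v$ is supported in $\Omega$, and that only $\zeta=1$ contributes. Unfolding $U$ shows that $A(\varphi_f,V)$ is the $\bar\psi$-Whittaker coefficient at $1$ of
\begin{equation}\label{theta}
g\longmapsto\sum_{\delta\in U_d(E)\backslash\GL_d(E)}\int_{\GL_d(\A_E)}F(h,e_d^t\delta gh)\,W(\delta gh)\,V(\det h)\,dh .
\end{equation}
For $p\in P_d(\C)$, we get the coefficient at $p$, up to the factor $|\det p|^{d+1}$, by translating $\varphi_f$ by $\diag(1_{d+1},\bar p)$ and replacing $V(t)$ by $V(t/\det p)$.

\subsection{The test functions}

\begin{lemma}\label{howe}
After twisting $\Pi$ by a character of finite order unramified outside $S$, we can choose $W_p$ and $f_p\in C_c^\infty(\Omega(\Q_p))$ for $p\in S$ with the following properties.
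\begin{enumerate}
\item The local integral $B$ of $W^0_{f_p}$ is non-zero, and $|\det h|$ is constant on the support of its integrand. The ideal $(\Delta_d)$ is constant on the support of $f_p$.
\item Every $\varphi_f$ is cuspidal, and its constituents are supercuspidal of unramified type above $p$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $n$ large, and put $K_n=1+p^nM_N(\cO_p)$. Translating by a diagonal matrix, we may replace $\psi$ by $\psi'=\psi(p^{-2n}\cdot)$. Let $c\in\Z_p[x]$ be monic of degree $N$ and irreducible modulo $p$. Choose $s\in\cO_p$ with $s-\bar s$ a unit. Identify $\cO_p^N$ with $\cO_p[x]/(c)$ by the basis $(x-s)^j$, $-d\le j\le d$.

Conjugation of coefficients defines a point $x_0\in X(\Z_p)$. The minor $\Delta_d(x_0)$ is a unit. Indeed, modulo a prime above $p$, a congruence $a(x)(x-s)^d\equiv b(x)(x-\bar s)^d\bmod c$ with $\deg a<d$ and $\deg b\le d$ is an equality, and so forces $a=0$.

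Let $\mu$ be multiplication by $x$, and put $\theta(k)=\psi'(\tr\mu(k-1))$ on $K_n$. This character is trivial on the stabiliser of $x_0$. Define $f_p(x_0\cdot k)=\theta(k)$, and $f_p=0$ elsewhere. Since $\mu$ has no invariant subspace modulo $p$, $\theta$ is non-trivial on the intersection of $K_n$ with the unipotent radical of any proper parabolic subgroup. This gives cuspidality. The supercuspidal components are of unramified type because $\mu$ generates an unramified field. This proves (2).

The upper left $d\times d$ block of $\mu$ is $s+J$, with $J$ the lower shift. Let $\eta$ consist of the first $d$ entries of $\mu e_N$; its first entry is a unit. Let $h_0$ be the polynomial in $J$ with $h_0\eta=e_1$. The matrix $\alpha h_0$ changes our basis to one consisting of monic polynomials of degrees $0,\dots,N-1$. In that basis $x_0$ is unipotent, and $\theta=\psi'$ on $U_N\cap K_n$. So $W^0_{f_p}(\alpha h_0)\neq0$. The argument of Lemma \ref{support} shows that $W^0_{f_p}(\alpha hu(z))$ is supported on $z\equiv0\bmod p^n$ and $h\in U_dh_0K_n$.

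It remains to find $W_p$ which transforms by $\theta^{-1}$ under $\GL_d\cap K_n$ and has $W_p(h_0)\neq0$. Twisting by a character removes the term in $s$. We can then take the translate of a Howe vector by $h_0^{-1}$. Since $E$ has finitely many units, the twist can be chosen unramified outside $S$.
\end{proof}

Let $T$ be large. We call a quantity \emph{negligible} if it is $O(T^{-j})$ for every $j$, and write $\approx$ for equality up to such a quantity. The \emph{size} of a locally constant function is a common bound for its values, its level and the height of its support. The letter $C_0$ denotes constants depending only on the data fixed so far.

\begin{lemma}\label{arch}
There is $f_T\in C_c^\infty(X(\R))$, with support of height at most $T^{C_0}$ and $j$-th derivatives $O_j(T^{C_0j})$, such that $|W^0_{f_T}(1)|\ge T^{-C_0}$. If the finite part of $f$ has size $T^{O(1)}$ and the components of Lemma \ref{howe}, then $\varphi_f$ is a sum of forms in polarized representations, up to a form negligible in every Sobolev norm.
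\end{lemma}

\begin{proof}
Let $\mu$ be a real lower bidiagonal matrix with distinct diagonal entries $\mu_j$ and subdiagonal entries $1$. For small real matrices $Y$ put
\[
f(e^{iY})=b(T^{1/2}Y)e^{-iT\tr\mu Y},
\]
with $b\ge0$ a fixed bump function. Let $f_T$ be the translate of $f$ by the real diagonal matrix for which this phase cancels $\bar\psi$. The integrand of $W^0_{f_T}(1)$ is then non-negative, which gives the lower bound.

Each element of the Lie algebra acts on $f$ by $T$ times a scalar, plus $T^{1/2}$ times a function of the same shape. So a generator of degree $j$ of the centre of the enveloping algebra acts by a scalar up to $O(T^{j-1/2})$, and this estimate can be iterated. Up to a negligible form, only those $\tau$ remain whose infinitesimal character is $(T\mu_j,-T\mu_j)_j+O(T^{3/4})$.

Each $\tau$ occurring in $\varphi_f$ has a non-zero period over $\GL_N(\A_\Q)$, so it is conjugate self-dual \cite{Fli91}. As the $\mu_j$ are distinct, every character in the parameter of $\tau_\infty$ is itself conjugate self-dual. Distinction then makes it trivial on $\R^\times$ \cite{Kem15}. Since $N$ is odd, $\tau$ is regular algebraic.
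\end{proof}

Apply Lemma \ref{kernel} on $P_N(\C)$. We take $\kappa$ fixed, with small support and non-zero archimedean integral $B$. We take for $\kappa'$ a bump function of radius $T^{-C_0}$ with $|\langle W^0_{f_T},\kappa'\rangle|\ge T^{-C_0}$. Put $f_\infty=R(\alpha^{-1})R(\lambda)f_T$. When computing $A$, we may by \eqref{apriori} truncate $f_\infty$ smoothly at height $T^{C_0}$, and we do so.

Fix a Whittaker function $\kappa_1$ for $\bar\psi$ on $P_d(E_S)$, supported close to $1$ and independent of $T$. Put $\ell(\Theta)=\langle W_\Theta,\kappa_1\rangle$. Averaging over $p\in P_d(\C)$, we obtain functionals $A^*$ and $B^*$ such that $A^*$ is $\ell$ of the function \eqref{theta}.

Finally, at a large prime $q$, let $f_q$ be the characteristic function of
\[
\{x\in X(\Z_q):xe\equiv e\bmod q\}.
\]

\begin{lemma}\label{isolate}
Fix $C$. Suppose that the remaining part of $f$ has size at most $T^C$, and that $V$ is bounded by $T^C$ and supported in $T^{-C}\le|t|\le T^C$. If $q$ is of the order of a sufficiently large fixed power of $T$, then $A^*\approx B^*$, and only the orbit of $1$ contributes to $B^*$.
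\end{lemma}

\begin{proof}
The first claim follows from Lemma \ref{arch}, Proposition \ref{fe} and \eqref{apriori}.

In $B^*$, the archimedean $h$ and $z$ lie in a fixed compact set modulo $U_d$, and Lemma \ref{kernel} reduces us to the compactly supported $f_T$. At the finite places, Lemma \ref{support} and the support of $W$ bound $z$ from above and the Iwasawa coordinates of $h$ from below. As $f_q$ is invariant under $Q(\cO_q)$, these bounds are $1$ at $q$. The product formula now shows that, modulo $U_d$, the element $hu(z)$ has height $T^{O(1)}$ independently of $q$, and lies in $Q(\cO_q)$ at $q$.

For a contributing $x\in X(\Q)$ and $i<N$, the number $\Delta_i(x)$ therefore has height $T^{O(1)}$ and is divisible by $q$. So it is zero. By \eqref{relevant} the orbit contains a scalar. This scalar has small height and is congruent to $1$ modulo $q$, so it is $1$.
\end{proof}

\subsection{An approximate eigenfunction}

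We will fix the constant $C$, and hence $q$, in the next subsection. Take first $f_p=\one_{X(\Z_p)}$ for all $p\notin S\cup\{q\}$. Take for $V$ a fixed narrow bump function of $|t|$, chosen so that only $h_p\in U_d\GL_d(\cO_p)$ contributes to $B^*$ for $p\notin S$. These local factors are positive, and almost all are $1$. Hence $|A^*|\ge T^{-C_0}$.

Split $A^*$ according to the ideal $\mathfrak c$ generated by $\det h$ outside $S$ in \eqref{theta}. It is integral, of norm at most $T^{C_0}$, and so it is prime to $q$. Moreover $\zeta=\pm\Delta_{d+1}/\Delta_d$ has height at most $T^{C_0}$ and is congruent to $1$ modulo $q$. So $\zeta=1$. At $p\nmid\mathfrak c$ outside $S$, the relevant part of $F_p$ is a constant multiple of
\[
F_p^0(h,\xi)=\one_{\GL_d(\cO_p)}(h)\,\one_{q^{-1}\cO_p^d}(\xi).
\]
Fix a $\mathfrak c$ whose term has absolute value at least $T^{-C_0}$. In this term $V$ is a function $V_\infty$ of $|\det h_\infty|$.

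Let $\Sigma$ be a finite set of primes outside $S\cup\{q\}$. Let $F\in C_c^\infty(\GL_d(E_\Sigma)\times E_\Sigma^d)$, with the ideal $(\det h)$ constant on its support. Let $\Theta_F$ be the function \eqref{theta} formed with $F_SV_\infty$, with $F$ at $\Sigma$, and with $F_p^0$ elsewhere. Write $\Theta$ when $\Sigma$ is empty. The level of $\Theta$ is independent of $T$. Substituting $h\mapsto g^{-1}h$ shows that its derivatives of order $j$ are
\begin{equation}\label{deriv}
O_j\bigl((q\|g\|)^{C_0}T^{C_0(j+1)}\bigr).
\end{equation}

\begin{lemma}\label{key}
Fix $C_1$, and let $C$ be large in terms of $C_1$. If $F$ has size at most $T^{C_1}$ and $t(h)=\int F(h,\xi)\,d\xi$, then $\ell(\Theta_F)\approx\ell(R(t)\Theta)$.
\end{lemma}

\begin{proof}
The function $t(h)\one_{\cO_\Sigma^d}(\xi)$ gives $R(t)\Theta$. Subtracting it, we may assume that $t=0$. Define $f_\Sigma$ on $\Omega$ to be the inverse Fourier transform of $F$ in the variable $y$, times the characteristic function of the set where $\zeta$ is a unit and the other entries of $u$ are integral. It vanishes on $y=0$. The orbit of $1$ samples $f$ only at points with $xe=e$. So Lemma \ref{isolate} gives $A^*\approx0$.

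It remains to discard the terms with $\mathfrak c\neq1$ outside $\Sigma$. Choose a new prime $r$ whose size is a large fixed power of $T$, and restrict $f_r$ to $\Delta_d\equiv1\bmod r$. Restrict $V$ to the ray class modulo $r$ of the term we want, and scale it to give $V_\infty$ there. Then $\mathfrak c$ has a generator congruent to $1$ modulo $r$, of norm at most $T^{C_0}$. So $\mathfrak c=1$. Thus $A^*$ is $\ell(\Theta_F)$ times a volume factor, which is at least $T^{-O(1)}$.
\end{proof}

Apply the lemma to $F=t(h)\one_{\cO_\Sigma^d}(\xi h^{-1})$, with $t$ a homogeneous spherical Hecke function. Then $\Theta_F=\hat t(\Pi)\Theta$, so that $\ell(R(t|\det|)\Theta)\approx\hat t(\Pi)\ell(\Theta)$. By the Casselman--Shalika formula, every value of a spherical Whittaker function is the value at $1$ of a Hecke translate. Put $W'=W^S|\det|^{-1}$. For $g\in\GL_d(\A_E^S)$ of height at most $T^{C_1/C_0}$ we get
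\begin{equation}\label{eigen}
\ell(R(g)\Theta)\approx W'(g)\,\ell(\Theta).
\end{equation}
Apply the lemma and \eqref{eigen} to the term $\mathfrak c$ fixed above. As that term is not small,
\begin{equation}\label{lower}
|\ell(\Theta)|\ge T^{-O(1)}.
\end{equation}

\subsection{Passage to the limit}

Let $\lambda_1$ be the kernel attached to $(\kappa_1,\kappa_1)$ by Lemma \ref{kernel}, and put $\Phi_T=R(\lambda_1)\Theta/\ell(\Theta)$. For $g\in\GL_d(\A_E^S)$ let
\[
\Phi(g)=\sum_{\gamma\in U_d(E)\backslash P_d(E)}\kappa_1(\gamma_S)W'(\gamma^Sg),
\]
which does not depend on $T$. By the product formula, the non-zero terms here and in \eqref{fourier} have $\gamma^Sg$ of height $O(\|g\|^{C_0})$ modulo $U_d$. So \eqref{eigen} and \eqref{lower} give $\Phi_T(g)\approx\Phi(g)$ for $\|g\|\le T^{C_1/C_0}$.

Let $\delta=T^{-C_0-1}$, with $C_0$ as in \eqref{deriv}. We now fix $C_1$ so large that, by weak approximation, these points are $\delta$-dense in the part of height at most $T$ of the automorphic quotient at our fixed level. The difference $\Phi_T-\Phi_{2T}$ is negligible at these points. Taylor's formula of order $j$ on balls of radius $O_j(\delta)$, together with \eqref{deriv}, bounds it by $O_j(T^{O(1)-j})$ on that whole part. Hence $\Phi_{2^i}$ converges to a continuous automorphic function of moderate growth which extends $\Phi$. We again call it $\Phi$.

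By density, $\Phi$ is a Hecke eigenfunction outside $S$, with the eigenvalues of $\Pi\otimes|\det|^{-1}$. It is not zero, because its Whittaker coefficient at $1$ is $\kappa_1(1)$. We may smooth it at infinity.

Take a minimal standard parabolic subgroup along which $\Phi$ has a non-zero constant term, with Levi factor $\prod_{i=1}^k\GL_{d_i}$. This constant term is cuspidal. Pair it with a suitable cusp form in some $\otimes\sigma_i$ to get a non-zero continuous function $b$ on $\R_{>0}^k$. At $v\notin S$, the Satake variables act on $b$ as the parameters of the $\sigma_{i,v}$ times translation of the $i$-th coordinate by a fixed power of $\mathrm Nv$. Each of these operators is a root of the Hecke polynomial of $\Phi$ at $v$.

Using two residue characteristics, we see that the translates of $b$ by a dense subgroup span a finite-dimensional space. This space is translation invariant, so it contains a quasi-character. Thus $\Pi$ agrees outside $S$ with an isobaric sum of twists of the $\sigma_i$. These twists are unitary, because the Satake parameters of $\Pi$ are roots of unity. This proves Theorem \ref{converse}. \qed

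\section{A Lemma about orbital integrals}\label{orb}

Let $k$ be $\R$ or $\Q_p$. For $Z\in M_n(k)$ put $\Delta(Z)=\det(e_1,Ze_1,\dots,Z^{n-1}e_1)$. The group $P_n$ acts simply transitively on the matrices with $\Delta\ne0$ and a given characteristic polynomial $c$. Let $Z_c$ be the companion matrix. For a Schwartz function $\phi$ and a right Haar measure, put
\[
O(c,\phi,s)=\int_{P_n(k)}\phi(g^{-1}Z_cg)|\det g|^{1-s}dg .
\]
This is the integral of $\phi|\Delta|^{s-1}$ over the fibre of $c$ against the invariant measure.

If $c$ is separable, then $\Delta$, as a function of the vector $e_1$, is a multiple of the norm form of $k[x]/(c)$. So the integral converges for $\re s>0$. It is continuous in $c$, and is bounded by a power of $|\disc c|^{-1}$ times a rapidly decreasing function of $c$. Let $\hat\phi$ be the Fourier transform for the trace form.

\begin{lemma}\label{germ}
Let $0<\re s_0<1$ and $s_0\notin\R$. If $k=\Q_p$, assume also that ${\rm Im}(s_0)\log p\notin\pi\Q$. Let $L_1,L_2$ be \'etale $k$-algebras of degree $n$. There are $\phi$ and $c$ such that $\hat\phi$ is compactly supported on matrices generating $L_1$, $k[x]/(c)\simeq L_2$, and $O(c,\phi,s_0)\ne0$.
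\end{lemma}

\begin{proof}
We first compute the nilpotent integral. Up to a constant,
\[
O(x^n,\phi,s)=\int_{U_n}\int\phi(u^{-1}Zu)\prod_i|Z_{i+1,i}|^{(n-i)(s-1)}dZ\,du,
\]
with $Z$ strictly lower triangular. Define $\Gamma_k(z)$ by requiring that $|x|^{z-1}$ has Fourier transform $\Gamma_k(z)|x|^{-z}$. Take $\re s$ slightly less than $1$. The inner integral becomes $\prod_{j<n}\Gamma_k(1-j(1-s))$ times an integral of $\hat\phi$ over the matrices which vanish above the superdiagonal, with weight $\prod|Z_{i,i+1}|^{(n-i)(1-s)-1}$.

The elements of $U_n$ with first row $e_1^t$ conjugate these matrices birationally onto $M_n$, with Jacobian $\prod|Z_{i,i+1}|^{n-1-i}$. So the integral that remains is
\[
\int_{M_n}\hat\phi(Z)\int_{\xi e_1=1}|\det(\xi,\xi Z,\dots,\xi Z^{n-1})|^{-s}d\xi\,dZ .
\]
Let $\hat\phi$ be supported near a matrix with $\Delta\ne0$ which generates $L_1=\prod k_i$. Identify $k^n$ with $L_1$ and write $\xi=\tr(a\,\cdot)$. Up to a nowhere vanishing continuous factor, the inner integral is the beta integral
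\[
\int_{\tr a=1}|\mathrm Na|^{-s}da=\frac{\prod_i\Gamma_{k_i}(1-s)}{\Gamma_k(n(1-s))}.
\]
None of these gamma factors has a zero or a pole at $s_0$. We can therefore choose $\hat\phi$ so that the continuation of $O(x^n,\phi,s)$ is non-zero at $s_0$.

Write $t\cdot c$ for the polynomial whose roots are $t$ times those of $c$. Let $\Xi$ be a bump function of integral $1$ on the polynomials defining $L_2$, and let $b$ be a bump function on $k$ with $b(0)=1$. Consider
\[
I(s,w)=\iint b(t)|t|^{w-1}\,\Xi(c)\,O(t\cdot c,\phi,s)\,dc\,dt .
\]
This is the integral of $|\Delta|^{s-1}|t|^{w-1}$ against a Schwartz function and an algebraic volume form. By resolution of singularities \cite{Ati70,Igu00} it is meromorphic. Its poles lie on lines $as+a'w\in\Z$, with $a,a'$ in a finite set of integers, taken modulo $2\pi i/\log p$ if $k=\Q_p$.

By our hypothesis, the only such line through $(s_0,0)$ is $w=0$. The residue along $w=0$ is a non-zero constant times $O(x^n,\phi,s)$. For $\re s$ large this holds because $O(c,\phi,s)$ is continuous at $x^n$, and it follows in general by continuation. So $I(s_0,w)$ is not identically zero. For $\re w$ large it is given by a convergent integral, and the lemma follows.
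\end{proof}

\section{The proof of the main theorem}\label{proof}

\begin{proof}[Proof of Theorem \ref{aut}]
Let $\rho$ be the sum of $\Ind_K^\Q\chi$ and $a$ trivial characters, with $a$ chosen so that $N=2\dim\rho+1$ is a prime at least $5$. Let $S$ consist of $2$, the primes where $\rho$ ramifies, and a prime $p_0$ split completely in $K$. Let $r>3$ be any prime such that all of $S$ splits in $E=\Q(\sqrt{-r})$, and let $\eta_r$ be the character of $E$.

For $\tau$ as in Theorem \ref{converse} and $\chi'$ of finite order, Theorem \ref{basechange} gives
\[
L(s,\tau\times\rho|_E\otimes\chi')=L(s,\tau_{KE}\otimes\chi\chi')\,L(s,\tau\otimes\chi')^a,
\]
with the same global $\epsilon$-factors. This is nice, so $\rho|_E$ is automorphic outside $S$. By \cite{AC89}, $\rho\oplus\rho\eta_r$ agrees outside $S\cup\{r\}$ with an isobaric representation $I_r$ over $\Q$.

For two such primes, strong multiplicity one gives $I_r\boxplus I_r\eta_{r'}\simeq I_{r'}\boxplus I_{r'}\eta_r$. Let $\sigma$ be the sum of the constituents of $I_r$ which are unramified at $r$. Comparing the parts unramified at $r$, we get $\sigma\boxplus\sigma\eta_{r'}\simeq I_{r'}$ for all $r'\ne r$. Given $p\notin S$, choose $r'$ with $\eta_{r'}(p)=1$. It follows that $\sigma_p$ corresponds to $\rho_p$. The order of the pole at $s=1$ shows that $\sigma$ contains $a$ trivial summands, which we remove.
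\end{proof}

\begin{proof}[Proof of Theorem \ref{removal}]
Let $K$ have degree $n$. One of $p=2$ and $p=3$ satisfies the hypothesis of Lemma \ref{germ}. Apply the lemma at $\infty$ with $L_1=\R^n$, and at $p$ with $L_1$ a field, taking $L_2=K\otimes k$ in both cases. By weak approximation, $K$ has a generator whose characteristic polynomial $c_0$ makes both local integrals non-zero at $s_0$.

Consider the other primes where $c_0$ is not integral or has bad discriminant, together with one further prime $q$. At each, let $\phi_v$ be the characteristic function of a small neighbourhood of $Z_{c_0}$. Elsewhere take $\phi_v=\one_{M_n(\Z_v)}$. Poisson summation gives
\[
\sum_{Z\in M_n(\Q)}\phi(g^{-1}Zg)=\sum_{Z\in M_n(\Q)}\hat\phi(g^{-1}Zg).
\]
For $g\in P_n(\A_\Q)$, only $Z$ with $\Delta(Z)\ne0$ and separable characteristic polynomial contribute. This is forced at $q$ on the left and at $p$ on the right.

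Integrate against $|\det g|^{1-s}$ over $P_n(\Q)\backslash P_n(\A_\Q)$, for $\re s>1$. Put $K_c=\Q[x]/(c)$. For $\phi_v=\one_{M_n(\Z_v)}$ and integral $c$, the local integral counts the $Z_c$-stable lattices in which $e_1$ is primitive, with weight ${\rm index}^{-s}$. It equals $\zeta_{K_c,v}(s)/\zeta_v(ns)$ if $v\nmid\disc c$. Dividing by this factor at all finite places, we obtain
\begin{equation}\label{poisson}
\sum_c\zeta_{K_c}(s)\,O^\natural(c,\phi,s)=\sum_c\zeta_{K_c}(s)\,O^\natural(c,\hat\phi,s),
\end{equation}
where the $O^\natural$ are holomorphic for $\re s>0$. On the left, $c$ runs over a subset of a lattice. The zeta functions and the finite factors grow polynomially in $c$, while the archimedean factor decays rapidly. The sum on the right is finite. So \eqref{poisson} holds near $s_0$.

Every $K_c$ on the right is a totally real field. Hence both sides vanish to order at least $m$ at $s_0$. Now shrink the support of $\phi_q$, normalising $O(c_0,\phi_q,s)$ to be independent of the support. By dominated convergence, the left side tends to its term $c_0$, uniformly near $s_0$. As $O^\natural(c_0,\phi,s_0)\ne0$, the function $\zeta_K$ vanishes to order at least $m$.
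\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $K$ be totally real. By Theorem \ref{aut}, $\zeta_K^S(s)=\prod L^S(s,\sigma_i)$ with the $\sigma_i$ unitary and cuspidal. The pole at $s=1$ shows that one $\sigma_i$ is trivial. The other factors are holomorphic for $\re s<1$, so $\zeta_K/\zeta$ is holomorphic in $0<\re s<1$.

The zeros of $\zeta$ in this strip are not real. Theorem \ref{removal} therefore extends the conclusion to every $K$. Outside the strip, both functions have a simple pole at $1$, and the only zeros of $\zeta$ are simple ones at the negative even integers, where $\zeta_K$ also vanishes.
\end{proof}

\section{Extensions and applications of the main theorem}\label{appl}

\begin{corollary}\label{artin}
An irreducible Artin representation $\rho$ of $G_\Q$ with totally real splitting field agrees at almost all primes with a cuspidal representation $\pi$. The exterior square of $\pi$ is automorphic in the same sense.
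\end{corollary}

\begin{proof}
By Brauer's theorem and Theorem \ref{aut}, $\rho=\sum n_i\sigma_i$ at almost all primes. Here the $\sigma_i$ are distinct cuspidal representations, tempered at those primes. Chebotarev's theorem and Rankin--Selberg theory, applied to $\sum_p|\tr\rho({\rm Frob}_p)|^2p^{-s}$, give $\sum n_i^2=1$. This proves the first claim. The second follows by applying it to the constituents of $\wedge^2\rho$.
\end{proof}

After a twist, this includes the even icosahedral representations.

\begin{corollary}\label{ext}
Let $\rho$ be a monomial Artin representation of $G_\Q$, and let $m$ be the order of the pole of $L(s,\wedge^2\rho)$ at $s=1$. Then $L(s,\wedge^2\rho)/\zeta(s)^m$ is entire.
\end{corollary}

\begin{proof}
The representation $\wedge^2\rho$ is again monomial. So its $L$-function is a product of entire Hecke $L$-functions and $m$ Dedekind zeta functions.
\end{proof}

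\begin{corollary}\label{adj}
Let $\pi$ be a unitary cuspidal representation of $\GL_n(\A_\Q)$ which is supercuspidal at three primes. Then $L(s,\pi\times\tilde\pi)/\zeta(s)$ is holomorphic in $0<\re s<1$. If $\pi$ is self dual, every non-trivial zero of $\zeta$ is a zero of $L(s,\pi,\wedge^2)L(s,\pi,{\rm Sym}^2)$.
\end{corollary}

\begin{proof}
Let $s_0$ be a zero of $\zeta$ of order $m$ in the strip. By the six exponentials theorem, $p^{-s_0}$ is transcendental for one of the three primes $p$. Take a test function $f$ on $\GL_n(\A_\Q)/\R_{>0}$ which is supported on regular elliptic elements at $p$, and is a cusp form at another of the three primes. As in \cite{JZ87}, integrate its kernel along the diagonal against the mirabolic Eisenstein series $E(g,\Phi,s)$.

The geometric side is a finite sum of holomorphic multiples of Dedekind zeta functions. So it vanishes to order at least $m$ at $s_0$. By the linear independence of Hecke characters, the same holds for the contribution of $\pi$. This contribution is the partial $L$-function times local sums $\sum_W\Psi(s,\pi_v(f_v)W,\overline W,\Phi_v)$ of Rankin--Selberg integrals.

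Away from $p$ we can choose these sums to have the same order at $s_0$ as the local $L$-factors. At $p$, after an unramified twist and for algebraic data, the sum is a rational function of $p^{-s}$ with algebraic coefficients. Its value at $s=1$ is a non-zero multiple of $\hat\Phi_p(0)\tr\pi_p(f_p)$. We can make this non-zero, since a supercuspidal character does not vanish identically on the elliptic set. By transcendence the sum is then non-zero at $s_0$, and the corollary follows.
\end{proof}

\begin{thebibliography}{LLHLM23}

\bibitem[AC89]{AC89} J. Arthur and L. Clozel. {\em Simple algebras, base change, and the advanced theory of the trace formula}. Princeton, 1989.

\bibitem[Ati70]{Ati70} M. Atiyah. Resolution of singularities and division of distributions. {\em Comm. Pure Appl. Math.} 23, 1970.

\bibitem[Avr81]{Avr81} G. Avrunin. Generic cohomology for twisted groups. {\em Trans. Amer. Math. Soc.} 268, 1981.

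\bibitem[BCGP25]{BCGP25} G. Boxer, F. Calegari, T. Gee and V. Pilloni. Modularity theorems for abelian surfaces. Preprint, 2025.

\bibitem[BLGGT14]{BLGGT14} T. Barnet-Lamb, T. Gee, D. Geraghty and R. Taylor. Potential automorphy and change of weight. {\em Ann. of Math.} 179, 2014.

\bibitem[Cal13]{Cal13} F. Calegari. The Artin conjecture for some $S_5$-extensions. {\em Math. Ann.} 356, 2013.

\bibitem[Car14]{Car14} A. Caraiani. Monodromy and local-global compatibility for $l=p$. {\em Algebra Number Theory} 8, 2014.

\bibitem[CHT08]{CHT08} L. Clozel, M. Harris and R. Taylor. Automorphy for some $l$-adic lifts of automorphic mod $l$ Galois representations. {\em Publ. Math. IH\'ES} 108, 2008.

\bibitem[CPS94]{CPS94} J. Cogdell and I. Piatetski-Shapiro. Converse theorems for $\GL_n$. {\em Publ. Math. IH\'ES} 79, 1994.

\bibitem[CPSK77]{CPSK77} E. Cline, B. Parshall, L. Scott and W. van der Kallen. Rational and generic cohomology. {\em Invent. Math.} 39, 1977.

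\bibitem[Die15]{Die15} L. Dieulefait. Automorphy of ${\rm Symm}^5(\GL(2))$ and base change. {\em J. Math. Pures Appl.} 104, 2015.

\bibitem[Fli91]{Fli91} Y. Flicker. On distinguished representations. {\em J. Reine Angew. Math.} 418, 1991.

\bibitem[Ger19]{Ger19} D. Geraghty. Modularity lifting theorems for ordinary Galois representations. {\em Math. Ann.} 373, 2019.

\bibitem[GHT17]{GHT17} R. Guralnick, F. Herzig and P. H. Tiep. Adequate subgroups and indecomposable modules. {\em J. Eur. Math. Soc.} 19, 2017.

\bibitem[HL04]{HL04} M. Harris and J.-P. Labesse. Conditional base change for unitary groups. {\em Asian J. Math.} 8, 2004.

\bibitem[Igu00]{Igu00} J. Igusa. {\em An introduction to the theory of local zeta functions}. Amer. Math. Soc., 2000.

\bibitem[Jac09]{Jac09} H. Jacquet. Archimedean Rankin--Selberg integrals. {\em Contemp. Math.} 489, 2009.

\bibitem[Jo20]{Jo20} Y. Jo. Derivatives and exceptional poles of the local exterior square $L$-function for $\GL_m$. {\em Math. Z.} 294, 2020.

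\bibitem[JPSS83]{JPSS83} H. Jacquet, I. Piatetski-Shapiro and J. Shalika. Rankin--Selberg convolutions. {\em Amer. J. Math.} 105, 1983.

\bibitem[JY26]{JY26} Y. Jo and A. Yadav. Finite-sum realization of archimedean Asai and exterior-square $L$-factors. arXiv:2608.12722.

\bibitem[JZ87]{JZ87} H. Jacquet and D. Zagier. Eisenstein series and the Selberg trace formula II. {\em Trans. Amer. Math. Soc.} 300, 1987.

\bibitem[Kem15]{Kem15} A. Kemarsky. Distinguished representations of $\GL_n(\C)$. {\em Israel J. Math.} 207, 2015.

\bibitem[KR12]{KR12} P. K. Kewat and R. Raghunathan. On the local and global exterior square $L$-functions of $\GL_n$. {\em Math. Res. Lett.} 19, 2012.

\bibitem[KW09]{KW09} C. Khare and J.-P. Wintenberger. Serre's modularity conjecture I. {\em Invent. Math.} 178, 2009.

\bibitem[LLHLM23]{LLHLM23} D. Le, B. V. Le Hung, B. Levin and S. Morra. Local models for Galois deformation rings and applications. {\em Invent. Math.} 231, 2023.

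\bibitem[Maz77]{Maz77} B. Mazur. Modular curves and the Eisenstein ideal. {\em Publ. Math. IH\'ES} 47, 1977.

\bibitem[NV21]{NV21} P. Nelson and A. Venkatesh. The orbit method and analysis of automorphic forms. {\em Acta Math.} 226, 2021.

\bibitem[Pre26]{Pre26} Two alternative proofs of Artin holomorphy and the extended Riemann hypothesis, with applications. arXiv:2612.28560.

\bibitem[Rag26]{Rag26} R. Raghunathan. On the exterior square $\varepsilon$-factors of $\GL_n$. arXiv:2607.04908.

\bibitem[Tho17]{Tho17} J. Thorne. A $2$-adic automorphy lifting theorem for unitary groups over CM fields. {\em Math. Z.} 285, 2017.

\bibitem[Uch75]{Uch75} K. Uchida. On Artin $L$-functions. {\em T\^ohoku Math. J.} 27, 1975.

\bibitem[vdW75]{vdW75} R. van der Waall. On a conjecture of Dedekind on zeta-functions. {\em Indag. Math.} 37, 1975.

\bibitem[Wag78]{Wag78} A. Wagner. Collineation groups generated by homologies of order greater than $2$. {\em Geom. Dedicata} 7, 1978.

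\bibitem[Yan20]{Yan20} L. Yang. A coarse Jacquet--Zagier trace formula for $\GL(n)$ with applications. arXiv:2003.03450.

\end{thebibliography}

\end{document}
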